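\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ascr}{\mathcal{A}}\newcommand{\Bscr}{\mathcal{B}}
\newcommand{\Cscr}{\mathcal{C}}\newcommand{\Dscr}{\mathcal{D}}
\newcommand{\Fscr}{\mathcal{F}}\newcommand{\Kscr}{\mathcal{K}}
\newcommand{\Nscr}{\mathcal{N}}\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Qscr}{\mathcal{Q}}\newcommand{\Rscr}{\mathcal{R}}
\newcommand{\Sscr}{\mathcal{S}}
\newcommand{\Perfscr}{\mathcal{P}\mathrm{erf}}\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\D}{\mathrm{D}}\newcommand{\K}{\mathrm{K}}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\TC}{\mathrm{TC}}
\newcommand{\cn}{\mathrm{cn}}\newcommand{\op}{\mathrm{op}}
\newcommand{\qc}{\mathrm{qc}}\newcommand{\coh}{\mathrm{coh}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Mod}{\mathrm{Mod}}
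\newcommand{\fp}{\mathrm{mod}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fib}{\mathrm{fib}}\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\id}{\mathrm{id}}\newcommand{\m}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\we}{\simeq}\newcommand{\iso}{\cong}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mainexample}[maintheorem]{Example}
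\newtheorem{mainremark}[maintheorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\title{Uniqueness of $\infty$-categorical enhancements\\ for derived schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the stable $\infty$-category of perfect complexes on a proper derived scheme of positive depth over a field of characteristic zero is determined by its homotopy category, and that every fully faithful triangulated functor out of this homotopy category lifts. This carries theorems of Orlov and Lunts--Orlov into derived algebraic geometry and applies to all proper quasi-smooth derived schemes of positive virtual dimension. The same results hold over complete local ring spectra of residue characteristic $p$ if the structure sheaf is $n$-truncated with $n\leq(p-1)\cdot\mathrm{depth}$. Uniqueness can fail in every depth $\leq -2$. The proof computes the obstruction groups by means of algebraic $K$-theory.

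\paragraph{Mathematics Subject Classification 2020.} 14A30, 14F08, 18G80, 18N60, 19D55.
\end{abstract}

\tableofcontents

\section{Introduction}

We ask when the stable $\infty$-category of perfect complexes on a derived scheme can be recovered from its homotopy category. For ordinary quasi-compact and quasi-separated schemes the answer is ``always'', by work of Lunts--Orlov, Canonaco--Stellari, Antieau, and Canonaco--Neeman--Stellari~\cite{lo,cs,antieau,cns,cns-metrics}. Those proofs rest on having, at least locally, generators with no negative self-extensions. The structure sheaf of a derived scheme has negative self-extensions. Antieau conjectured that uniqueness survives if they lie in a bounded range of degrees~\cite[Section~8.5]{antieau}, but boundedness alone is not enough; see~\cite{rsv} and Theorem~\ref{mt:sharp} below. We show that a positivity condition restores uniqueness.

Call an equivalence of ordinary categories $\Phi\colon h\Cscr\to h\Dscr$ between homotopy categories of stable $\infty$-categories {\bf graded} if $\Phi\Sigma\iso\Sigma\Phi$. Nothing is required of distinguished triangles. Call a small stable $\infty$-category $\Cscr$ {\bf rigid} if, for every stable $\Dscr$ and every graded equivalence $\Phi\colon h\Cscr\to h\Dscr$, there is an equivalence $f\colon\Cscr\to\Dscr$ with $hf\iso\Phi$, and any two such $f$ are equivalent.

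Our geometric setting is the following.
\begin{itemize}
\item $\Lambda$ is a connective noetherian $\EE_\infty$-ring such that $\pi_0\Lambda$ is a complete local ring, with maximal ideal $\m$ and residue characteristic $p\geq 0$. The main case is a field.
\item $X$ is a noetherian spectral $\Lambda$-scheme whose underlying scheme is proper over $\pi_0\Lambda$. Derived schemes are included through their underlying spectral schemes.
\item $\Rscr$ is a connective $\EE_1$-algebra in $\Dscr_\qc(X)$ with coherent homotopy sheaves. The main case is $\Rscr=\Oscr_X$.
\end{itemize}
Write $\Dscr(X,\Rscr)$ for the $\infty$-category of right $\Rscr$-modules in $\Dscr_\qc(X)$ and $\Perfscr(X,\Rscr)$ for its compact objects. We say that $\Rscr$ has {\bf depth at least $\delta$} if the local cohomology group $\mathrm{H}^i_x(\Rscr)=\pi_{-i}\Gamma_x(\Rscr)$ vanishes for all $i<\delta$ and all closed points $x$. Depth can be negative when $\Rscr$ is not discrete.

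\begin{maintheorem}\label{mt:main}
Suppose that $\Rscr$ is $n$-truncated and has depth at least $\delta\geq 1$. If $p>0$, suppose also that $n\leq(p-1)\delta$. Then $\Perfscr(X,\Rscr)$ is rigid.
\end{maintheorem}

The last hypothesis is automatic when $p>n$, and in particular for ordinary schemes.

\begin{maincorollary}\label{mc:lift}
Under the hypotheses of Theorem~\ref{mt:main}, every fully faithful triangulated functor $\Perf(X,\Rscr)\to h\Dscr$, with $\Dscr$ stable, is isomorphic to $hf$ for an exact functor $f\colon\Perfscr(X,\Rscr)\to\Dscr$.
\end{maincorollary}

\begin{maincorollary}\label{mc:unique}
Under the hypotheses of Theorem~\ref{mt:main}, each of $\Perf(X,\Rscr)$, $\D^b_\coh(X,\Rscr)$, and $\D(X,\Rscr)$ has a unique $\infty$-categorical enhancement.
\end{maincorollary}

For smooth projective varieties, Corollary~\ref{mc:lift} is a form of Orlov's representability theorem~\cite{orlov}. Lunts and Orlov treated projective schemes of positive depth~\cite{lo}, and Olander treated smooth proper varieties~\cite{olander}. The most general statement we know is strong uniqueness of linear enhancements for ordinary proper schemes of positive depth over a field~\cite{cns-metrics}. For non-discrete ring spectra there are rigidity theorems of Schwede for the sphere~\cite{schwede} and of Hutschenreuter for many of its truncations~\cite{hut}, which use specific Toda brackets. We know of no earlier general uniqueness theorem for derived schemes.

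\begin{mainexample}
Let $X$ be a proper quasi-smooth derived scheme of virtual dimension $v$ over a field. Locally $\Oscr_X$ is the Koszul complex of $c$ functions on a smooth scheme of dimension $v+c$. Hence it has depth $v$ and is $(\dim X-v)$-truncated. The results above therefore apply whenever $v\geq 1$ in characteristic zero, and whenever $v\geq 1$ and $\dim X\leq pv$ in characteristic $p$. Subject to these inequalities, this covers derived intersections of smooth subvarieties of a smooth proper variety, derived Quot schemes of smooth projective curves, and proper derived moduli schemes of stable sheaves on smooth projective surfaces.
\end{mainexample}

Antieau's conjecture predicts that $\D(R)$ has a unique enhancement for every truncated connective $\EE_1$-ring $R$. Under a finiteness hypothesis, this becomes true once enough variables are adjoined.

\begin{maincorollary}\label{mc:stable}
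Let $R$ be a connective $n$-truncated $\EE_1$-$\Lambda$-algebra whose homotopy groups are finitely generated over $\pi_0\Lambda$. If $d\geq\max(1,2n)$, then $\Perfscr(R[[x_1,\ldots,x_d]])$ and $\Perfscr(\PP^d_R)$ are rigid. If $p=0$, it suffices that $d\geq n+1$.
\end{maincorollary}

For instance, $R$ can be any finite-dimensional connective dg algebra over any field, or any truncation of a $p$-complete sphere. Our second theorem shows that the depth hypothesis is close to optimal in every dimension.

\begin{maintheorem}\label{mt:sharp}
Let $\Lambda=\CC[[x_1,\ldots,x_d]]$ and let $R=\Lambda\oplus\Lambda[n]$ be the trivial square-zero extension, which has depth $d-n$. If $d-n\leq-2$, then $\Perf(R)$ and $\D(R)$ each have two inequivalent $\infty$-categorical enhancements.
\end{maintheorem}

This example is a Koszul dual variant of one due to Rizzardo, Symons, and Van den Bergh~\cite{rsv}. The bound comes from the algebraicity theorem of Patchkoria and Pstr\k{a}gowski~\cite{pp}.

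\begin{mainremark}\label{mr:limits}
The isomorphism $hf\iso\Phi$ is an isomorphism of ordinary functors. We do not claim that it respects a chosen isomorphism $\Phi\Sigma\iso\Sigma\Phi$, nor that $f$ is $\Lambda$-linear. Depths $0$ and $-1$, and non-proper $X$, are left open.
\end{mainremark}

Here is the idea of the proof. We choose no generators. Instead we lift $\Phi$ on all objects at once, through the Postnikov tower of the mapping spaces. The obstructions lie in the topological Hochschild cohomology of $\Cscr$ regarded as an \emph{additive} $\infty$-category. Obstruction theories of this kind are old~\cite{dks,muro}; the difficulty is that the groups involve every object of $\Cscr$. Serre duality turns them into Hochschild homology groups, and by Dundas and McCarthy these form the linear part of twisted nil $K$-theory. For nil $K$-theory, the difference between $\Cscr$ as an additive and as a stable $\infty$-category is governed by an abelian category, so d\'evissage kills it in non-negative degrees. What remains is a localizing invariant of $\Cscr$, which can be estimated Zariski locally. Positive depth says exactly that the dualizing complex is $1$-connective, which is the range in which the Goodwillie tower of $K$-theory converges.

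Section~\ref{sec:covers} sets up the obstruction theory, and Section~\ref{sec:nil} collects what we need from $K$-theory. Section~\ref{sec:comparison} contains the key comparison theorem, whose hypotheses are verified for the Serre bimodule in Section~\ref{sec:serre}. Theorem~\ref{mt:main} and its corollaries are proved in Section~\ref{sec:proofs}, and Theorem~\ref{mt:sharp} in Section~\ref{sec:examples}.

\paragraph{Conventions.} Indexing is homological. Mapping spectra are written $\hom$, and $\Hom=\pi_0\hom$. Script letters denote $\infty$-categories, and the corresponding roman letters denote their homotopy categories. An enhancement of a triangulated category is a stable $\infty$-category with that triangulated homotopy category, and uniqueness is up to equivalence of $\infty$-categories. The functor $\K$ is nonconnective $K$-theory~\cite{bgt}. A spectrum is {\bf free} if it is a finite sum of copies of the sphere $\Sph$.

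\section{Connective covers of stable $\infty$-categories}\label{sec:covers}

A {\bf spectral category} is a small $\infty$-category enriched in spectra. We identify a bimodule $M$ over a spectral category $\Ascr$ with a colimit preserving endofunctor of $\Mod(\Ascr)$, so that $M(X,Y)=\hom(X,MY)$. We write $\THH(\Ascr;M)$ for the topological Hochschild homology spectrum and $\THH^s(\Ascr;M)$ for the cohomology groups.

In this section $\Cscr$ is a small idempotent complete stable $\infty$-category. It is a spectral category with $\Mod(\Cscr)=\Ind(\Cscr)$. Let $\Cscr^\cn$ be the spectral category with the same objects and with mapping spectra $\tau_{\geq 0}\hom(X,Y)$. A $\Cscr$-bimodule $F$ gives a $\Cscr^\cn$-bimodule $F^\cn(X,Y)=\tau_{\geq 0}\hom(X,FY)$. We also have the discrete $\Cscr^\cn$-bimodules
$$\Pi_j(X,Y)=\pi_j\hom(X,Y)=\Hom(\Sigma^jX,Y).$$

The $\infty$-category $\Mod(\Cscr^\cn)$ consists of the finite product preserving functors $\Cscr^\op\to\Sp$, and $\Ind(\Cscr)$ is the full subcategory of exact functors. For $Y\in\Ind(\Cscr)$, put $\nu Y=\tau_{\geq 0}\hom(-,Y)$. The functor $\nu$ preserves filtered colimits.

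Let $\fp(h\Cscr)$ be the category of finitely presented additive presheaves of abelian groups on $h\Cscr$. By Freyd~\cite{freyd}, it is closed under kernels, cokernels, and extensions among all additive presheaves. Its projective objects and its injective objects are both exactly the representables, and each of its objects is the kernel of a map of representables.

Part (a) of the next lemma is known; see~\cite[Section~5]{rsw} and the references there.

\begin{lemma}\label{lem:acyclic}
Let $\Kscr\subseteq\Mod(\Cscr^\cn)$ consist of the bounded objects whose homotopy presheaves lie in $\fp(h\Cscr)$.
\begin{enumerate}
\item[\rm (a)] $\Kscr$ is a thick subcategory of $\Perfscr(\Cscr^\cn)$ with a bounded $t$-structure whose heart is $\fp(h\Cscr)$. Its right orthogonal in $\Mod(\Cscr^\cn)$ is $\Ind(\Cscr)$.
\item[\rm (b)] If $F$ is a $\Cscr$-bimodule, then $F^\cn\nu\we\nu F$. The functor $F^\cn$ sends $\Kscr^\heartsuit$ to discrete objects of $\Ind(\Kscr)$, and it restricts to $F$ on $\Ind(\Cscr)$.
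\end{enumerate}
\end{lemma}

\begin{proof}
If $X\to Y\to Z$ is a cofiber sequence in $\Ind(\Cscr)$, then the long exact sequence shows that the total cofiber of $\nu X\to\nu Y\to\nu Z$ is discrete and equals the cokernel of $\Hom(-,Y)\to\Hom(-,Z)$. Cofiber sequences in $\Cscr$ yield in this way precisely the objects of $\fp(h\Cscr)$. So these objects are compact, and a functor is right orthogonal to all of their shifts if and only if it is exact. The pointwise $t$-structure restricts to $\Kscr$ by Freyd's theorem. This proves (a).

The equivalence $F^\cn\nu\we\nu F$ holds on $\Cscr$ by definition and extends to $\Ind(\Cscr)$ by filtered colimits. Thus $F^\cn$ takes the total cofiber attached to $X\to Y\to Z$ to the one attached to $FX\to FY\to FZ$. The latter is discrete and is a filtered colimit of objects of $\fp(h\Cscr)$. The last claim follows from the formula $\hom(-,Y)\we\colim_m\Sigma^{-m}\nu\Sigma^mY$.
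\end{proof}

\begin{proposition}\label{prop:obstruction}
Suppose that $\THH^s(\Cscr^\cn;\Pi_j)=0$ for all $j\geq 1$ and $s\geq 2$. Let $\Phi\colon h\Cscr\to h\Dscr$ be a graded equivalence. Then there is a functor $f\colon\Cscr\to\Dscr$ with $hf\iso\Phi$, and any two exact functors with this property are equivalent.
\end{proposition}

\begin{proof}
Put $\Ascr=\Cscr^\cn$. Let $\Bscr$ be the spectral category with the same objects and with $\Bscr(X,Y)=\tau_{\geq 0}\hom_\Dscr(\Phi X,\Phi Y)$. We work with spectral categories on this fixed set of objects. An equivalence of additive categories is additive, so $\Phi$ gives a map $\Ascr\to\pi_0\Bscr$. Since $\Phi$ is graded, $\pi_j\Bscr\iso\Pi_j$ as $\Ascr$-bimodules.

For $j\geq 1$, the map $\tau_{\leq j}\Bscr\to\tau_{\leq j-1}\Bscr$ is a square-zero extension by $\Pi_j[j]$; see~\cite[Section~7.4.1]{ha} or~\cite{ds} for one object and~\cite{hnp} in general. Derivations of $\Ascr$ are corepresented by the fiber of the multiplication $\bigoplus_X\Ascr(X,-)\otimes\Ascr(-,X)\to\Ascr$, whose source is a projective bimodule. Hence, for $i\geq 1$, homotopy classes of derivations with values in $\Pi_j[i]$ form the group $\THH^{i+1}(\Ascr;\Pi_j)$. So the obstruction to lifting a map $\Ascr\to\tau_{\leq j-1}\Bscr$ to $\tau_{\leq j}\Bscr$ lies in $\THH^{j+2}(\Ascr;\Pi_j)$, and the components of the space of lifts form a torsor under $\THH^{j+1}(\Ascr;\Pi_j)$.

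Both groups vanish. The space of lifts of $\Ascr\to\pi_0\Bscr$ to $\Bscr$ is thus the limit of a tower which starts at a point and whose maps have non-empty connected fibers. Such a limit is non-empty and connected. Applying $\Omega^\infty$ to a lift gives $f$. Conversely, an exact functor $f$ together with an isomorphism $hf\iso\Phi$ determines a lift, which gives the uniqueness.
\end{proof}

The functor $f$ is not obviously exact. The following lemma, which adapts an argument of Heller~\cite{heller}, will show that it is.

\begin{lemma}\label{lem:detection}
Let $\Dscr$ be stable and let $f\colon\Cscr\to\Dscr$ be a functor such that $hf$ is a graded equivalence. If $f$ is not an equivalence, then there is a non-zero object $A\in\Cscr$ such that every subobject of $\Hom(-,A)$ in $\fp(h\Cscr)$ is a direct summand.
\end{lemma}

\begin{proof}
Since $f$ preserves zero objects, there is a natural map $\alpha\colon\Sigma f\to f\Sigma$. If $\alpha$ is invertible, then $f$ is an equivalence, because $\pi_j\Map(X,Y)=\Hom(\Sigma^jX,Y)$. Identify $h\Dscr$ with $h\Cscr$ by means of $hf$, and write $\Sigma'$ for the suspension coming from $\Dscr$. Then $\alpha$ is a natural transformation $\Sigma'\to\Sigma$ of autoequivalences of $h\Cscr$, and hence of $\fp(h\Cscr)$.

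Let $g\colon X\to Y$ be a map in $\Cscr$. Applying $f$ to the pushout squares that define its cofiber sequence gives a commutative diagram in $h\Dscr$
$$\begin{CD}
fX@>>>fY@>>>\cofib(fg)@>>>\Sigma fX@>>>\Sigma fY\\
@|@|@VVV@VV{\alpha_X}V@VV{\alpha_Y}V\\
fX@>>>fY@>>>f\cofib(g)@>>>f\Sigma X@>>>f\Sigma Y.
\end{CD}$$
In $\fp(h\Cscr)$, each row is the beginning of an injective resolution of $M=\ker\Hom(-,g)$. The induced map on third cosyzygies is $\alpha_M\colon\Sigma'M\to\Sigma M$. Thus $\alpha_M$ is invertible modulo maps that factor through injectives, for every $M\in\fp(h\Cscr)$.

Now use an isomorphism $\Sigma'\iso\Sigma$ to convert $\alpha$ into a natural endomorphism $z$ of the identity of $\fp(h\Cscr)$. By the previous paragraph, every object annihilated by $z$ is injective. If $\alpha$ is not invertible, then $z$ has a non-zero kernel or cokernel on some representable object. This kernel or cokernel is annihilated by $z$, as are all of its subobjects. So it is representable, and all of its subobjects are summands.
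\end{proof}

\section{Twisted nil $K$-theory}\label{sec:nil}

Let $M$ be a bimodule over a spectral category $\Ascr$, and let $\Ascr\oplus\Sigma^{-1}M$ be the trivial square-zero extension. Define
\begin{align*}
N(\Ascr;M)&=\cofib\bigl(\K(\Ascr)\to\K(\Ascr\oplus\Sigma^{-1}M)\bigr),\\
P(\Ascr;M)&=\colim_m\Omega^mN(\Ascr;\Sigma^mM),\\
Q(\Ascr;M)&=\fib\bigl(N(\Ascr;M)\to P(\Ascr;M)\bigr).
\end{align*}
These are Morita invariant functors of the pair $(\Ascr,M)$. The functor $P(\Ascr;-)$ is the linearization of the reduced functor $N(\Ascr;-)$, so it is exact~\cite[Section~6.1.1]{ha}. We write $N_M$, $P_M$, and $Q_M$ for the functors from finite spectra to spectra obtained by evaluating at $M\otimes V$.

The results in this section are standard or are easy consequences of standard results. We give proofs because we need them for categories with many objects.

\begin{lemma}\label{lem:localization}
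Let $\Kscr$ be a thick subcategory of a small stable $\infty$-category $\Sscr$. Let $F$ be a bimodule which preserves both $\Ind(\Kscr)$ and its right orthogonal $\Ind(\Sscr/\Kscr)$. Then there is a fiber sequence $N(\Kscr;F)\to N(\Sscr;F)\to N(\Sscr/\Kscr;F)$.
\end{lemma}

\begin{proof}
Write $\Sscr'=\Perfscr(\Sscr\oplus\Sigma^{-1}F)$, and define $\Kscr'$ and $(\Sscr/\Kscr)'$ likewise. The functor $\Kscr'\to\Sscr'$ is fully faithful on generators, hence fully faithful. The induction functor $i\colon\Ind(\Sscr)\to\Ind(\Sscr')$ has monad $\id\oplus\Sigma^{-1}F$. For $Y\in\Sscr$, let $Y_1\to Y\to Y_2$ be the cofiber sequence with $Y_1\in\Ind(\Kscr)$ and $Y_2$ right orthogonal to $\Kscr$. Then $iY_1\in\Ind(\Kscr')$, and the hypothesis implies that $iY_2$ is right orthogonal to $\Kscr'$. So the mapping spectrum from $iX$ to $iY$ in $\Sscr'/\Kscr'$ is $\hom(X,Y_2\oplus\Sigma^{-1}FY_2)$. This is also the mapping spectrum in $(\Sscr/\Kscr)'$. Hence $\Sscr'/\Kscr'\to(\Sscr/\Kscr)'$ is an equivalence up to idempotent completion, and we apply the localization theorem.
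\end{proof}

The next lemma goes back to Waldhausen~\cite{waldhausen}. For ring spectra it is due to Land and Tamme~\cite[Section~4]{lt}. Let $T(M)=\bigoplus_{k\geq 0}M^{\otimes k}$ be the tensor algebra over $\Ascr$.

\begin{lemma}\label{lem:tensor}
There is an equivalence $\Sigma N(\Ascr;M)\we\cofib\bigl(\K(\Ascr)\to\K(T(M))\bigr)$, natural in $M$.
\end{lemma}

\begin{proof}
Let $\Bscr$ be the triangular spectral category made of two copies of $\Ascr$, with objects $X_0$ and $X_1$, such that $\Bscr(X_0,Y_1)=\Ascr(X,Y)\oplus M(X,Y)$ and $\Bscr(X_1,Y_0)=0$. By additivity, $\K(\Bscr)\we\K(\Ascr)^{\oplus 2}$. The cofibers of the maps $(\id,0)\colon X_0\to X_1$ span a spectral category with mapping spectra $\Ascr(X,Y)\oplus\Sigma^{-1}M(X,Y)$. Giving $M$ weight one shows that this is the trivial square-zero extension.

A $\Bscr$-module is a pair of $\Ascr$-modules $U_0,U_1$ with maps $U_1\to U_0$ and $MU_1\to U_0$. It is right orthogonal to the cofibers above exactly when the first map is an equivalence. Such modules are the $T(M)$-modules. We obtain a natural fiber sequence
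$$\K(\Ascr\oplus\Sigma^{-1}M)\to\K(\Ascr)^{\oplus 2}\to\K(T(M)).$$
Compare it with the sequence for $M=0$.
\end{proof}

Let $S^m_\bullet=\Delta^m/\partial\Delta^m$, so that $\Sigma^\infty S^m_\bullet$ is a simplicial free spectrum with realization $\Sph^m$. Say that a functor $G$ from finite spectra to spectra {\bf respects spheres} if $|G(\Sigma^\infty S^m_\bullet)|\to G(\Sph^m)$ is an equivalence for all $m\geq 1$.

\begin{lemma}\label{lem:realization}
Suppose that $\Ascr$ and $M$ are connective and that, for each pair of objects $X,Y$, we have $\pi_0M^{\otimes k}(X,Y)=0$ for $k\gg 0$. Then $N_M(V)$ is connective for free $V$, and $N_M$ respects spheres.
\end{lemma}

\begin{proof}
Fix a finite set of objects. Let $R$ and $B(V)$ be the endomorphism rings of their direct sum over $\Ascr$ and over $T(M\otimes V)$, respectively. By Lemma~\ref{lem:tensor} and continuity of $K$-theory, $\Sigma N_M(V)$ is the filtered colimit, over all such finite sets, of $\cofib(\K(R)\to\K(B(V)))$.

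For connective $V$, the kernel of the split surjection $\pi_0B(V)\to\pi_0R$ is nilpotent, since it lives in finitely many positive weights. For $i\leq 0$, the group $\K_i$ of a connective ring spectrum depends only on $\pi_0$~\cite[Theorem~9.53]{bgt} and is unchanged by nilpotent extensions. So $\K_i(R)\iso\K_i(B(V))$ for $i\leq 0$. This proves the first claim.

Put $B_\bullet=B(\Sigma^\infty S^m_\bullet)$, so that $|B_\bullet|\we B(\Sph^m)$. By nilpotence, $\GL_l(B(V))$ is the preimage of $\GL_l(\pi_0R)$ in the space of $l\times l$ matrices over $B(V)$. Since $\Omega^\infty$ preserves realizations of connective spectra, $|\GL_l(B_\bullet)|\we\GL_l(|B_\bullet|)$. Now $\Omega^\infty\tau_{\geq 1}\K(B)\we\mathrm{B}\GL(B)^+$, so the map $|\Omega^\infty\tau_{\geq 1}\K(B_\bullet)|\to\Omega^\infty\tau_{\geq 1}\K(|B_\bullet|)$ is a homology isomorphism of connected infinite loop spaces. It is therefore an equivalence. As $\tau_{\leq 0}\K$ is constant, the second claim follows.
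\end{proof}

\begin{theorem}[Dundas--Goodwillie--McCarthy, Lindenstrauss--McCarthy]\label{thm:trace}\leavevmode
\begin{enumerate}
\item[\rm (a)] If $\Ascr$ and $M$ are connective, then $P(\Ascr;M)\we\THH(\Ascr;M)$.
\item[\rm (b)] Let $R$ be a connective $\EE_1$-ring and let $M$ be a $c$-connective bimodule with $c\geq 1$. There is a decreasing filtration $N(R;M)=\mathrm{Fil}^1\leftarrow\mathrm{Fil}^2\leftarrow\cdots$, natural in $M$, such that $\mathrm{Fil}^2=Q(R;M)$, the term $\mathrm{Fil}^k$ is $kc$-connective, and
$$\mathrm{Fil}^k/\mathrm{Fil}^{k+1}\we\THH(R;M^{\otimes k})_{hC_k}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
For ring spectra, (a) is the theorem that the trace identifies stable $K$-theory with $\THH$; see~\cite{dm} and~\cite[Chapter~5]{dgm}. The trace is defined for spectral categories, and the general case follows by Morita invariance and filtered colimits over finite sets of objects.

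For discrete $R$, part (b) is the main result of~\cite{lm}. We recall the usual deduction in general. By Lemma~\ref{lem:tensor} and the main theorem of~\cite{dgm}, $\Sigma N(R;M)$ is the fiber of $\TC(T(M))\to\TC(R)$. For $k\geq 1$, the weight $k$ summand of $\THH(T(M))$ is $S^1_+\wedge_{C_k}\THH(R;M^{\otimes k})$, which is $kc$-connective. The cyclotomic Frobenius at a prime $\ell$ multiplies weights by $\ell$~\cite[Appendix~A]{ammn}. So the parts of weight at least $k$ form a filtration by cyclotomic spectra whose graded pieces have null Frobenius maps. By the formula of Nikolaus and Scholze~\cite{ns}, $\TC$ of the $k$th graded piece is $\Sigma\THH(R;M^{\otimes k})_{hC_k}$. The filtration is complete because $\TC$ lowers connectivity by at most one. This gives the graded pieces and the connectivity of $\mathrm{Fil}^k$. Finally, the first graded piece is exact in $M$ and $\mathrm{Fil}^2$ is $2c$-connective, so the first graded piece is the linearization.
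\end{proof}

We will need to discard the layers of small weight $k\geq 2$ in a way that makes sense for all $\Ascr$ and $M$.

\begin{construction}\label{con:L}
Fix integers $r\geq 2$ and $a$, and put $q(t)=\prod_{k=2}^{r-1}(t-a^k)$. Multiplication by $a$ is a natural endomorphism of the identity functor of finite spectra. It induces an endomorphism $[a]$ of every functor $G$ from finite spectra to spectra. Set
$$LG=\colim\bigl(G\xrightarrow{q([a])}G\xrightarrow{q([a])}\cdots\bigr).$$
The operation $L$ is exact and commutes with colimits, with Postnikov truncations, and with linearization. If $G$ is exact, then $[a]$ acts on homotopy groups as multiplication by $a$, so $L$ inverts the integer $q(a)$.

Call a spectral category {\bf $(r,a)$-local} if the integer $(r-1)!\,q(a)$ acts invertibly on its mapping spectra. In that case $LP_M\we P_M$ for every bimodule $M$.
\end{construction}

\begin{lemma}\label{lem:estimate}
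Let $R$ be a connective $(r,a)$-local $\EE_1$-ring and let $M$ be a $c$-connective bimodule with $c\geq 1$. Then $LQ_M(V)$ is $rc$-connective for free $V$.
\end{lemma}

\begin{proof}
For $2\leq k<r$, the integer $k$ is invertible. So the homotopy groups of the $k$th graded piece in Theorem~\ref{thm:trace}(b) are quotients of $\pi_*\THH(R;(M\otimes V)^{\otimes k})$, on which $[a]$ acts as $a^k$. Hence $L$ kills these pieces, and $LQ_M(V)\we L\mathrm{Fil}^r$.
\end{proof}

\section{A comparison theorem}\label{sec:comparison}

In this section $\Cscr$ is a small idempotent complete stable $\infty$-category and $F$ is a $\Cscr$-bimodule. We study the evident map of pairs $(\Cscr^\cn,F^\cn)\to(\Cscr,F)$.

We use the following form of d\'evissage, due to Burklund and Levy~\cite[Theorem~1.3]{bl}. Let $\Kscr\to\Kscr'$ be an exact functor of small idempotent complete stable $\infty$-categories whose image generates $\Kscr'$ as a thick subcategory. Suppose that $\Kscr$ has a bounded $t$-structure and that the functor is fully faithful on the heart. Then $\Kscr'$ has a bounded $t$-structure, and $\K_i(\Kscr)\iso\K_i(\Kscr')$ for $i\geq 0$. By~\cite{agh}, both groups $\K_{-1}$ vanish.

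\begin{proposition}\label{prop:devissage}
The fiber of $N(\Cscr^\cn;F^\cn)\to N(\Cscr;F)$ is $(-2)$-truncated.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:acyclic} and~\ref{lem:localization}, the fiber is $N(\Kscr;F^\cn)$. Put $\Kscr'=\Perfscr(\Kscr\oplus\Sigma^{-1}F^\cn)$. For $U,U'\in\Kscr^\heartsuit$, the mapping spectrum between their images in $\Kscr'$ is
$$\hom(U,U')\oplus\Sigma^{-1}\hom(U,F^\cn U').$$
Since $U$ and $F^\cn U'$ are discrete, the second summand is $(-1)$-truncated and does not contribute to the mapping space. So $\Kscr\to\Kscr'$ is fully faithful on the heart. The split injection $\K(\Kscr)\to\K(\Kscr')$ is therefore an isomorphism on $\pi_i$ for $i\geq-1$.
\end{proof}

One cannot simply linearize this statement, because $(\Sigma F)^\cn$ is not $\Sigma(F^\cn)$. But connective covers do commute with direct sums, and suspensions can be built simplicially from direct sums. This motivates the next definition.

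\begin{definition}\label{def:convergent}
Suppose that $\Cscr$ is $(r,a)$-local. Call $F$ {\bf convergent} if
\begin{enumerate}
\item[(i)] for all $X,Y\in\Cscr$, we have $\Hom(X,F^kY)=0$ for $k\gg 0$;
\item[(ii)] $N_F$ respects spheres;
\item[(iii)] $LQ_F(V)$ is connective for every free spectrum $V$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:comparison}
If $F$ is convergent, then the map
$$\THH(\Cscr^\cn;F^\cn)\we P(\Cscr^\cn;F^\cn)\to P(\Cscr;F)$$
exhibits its source as the connective cover of its target.
\end{theorem}

\begin{proof}
The source is connective, so it suffices to prove that the fiber is $(-2)$-truncated. For a finite spectrum $V$, put
$$W(V)=\fib\bigl(N(\Cscr^\cn;F^\cn\otimes V)\to N(\Cscr;F\otimes V)\bigr).$$
The fiber in question is $\colim_m\Omega^mW(\Sph^m)$. Since $L$ does not change $P_{F^\cn}$ or $P_F$, it is also $\colim_m\Omega^mLW(\Sph^m)$.

By Lemma~\ref{lem:acyclic}(b), $(F^\cn)^{\otimes k}\we(F^k)^\cn$. So condition (i) lets us apply Lemma~\ref{lem:realization} to $(\Cscr^\cn,F^\cn)$. Together with (ii), this shows that $W$, and hence $LW$, respects spheres.

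Now let $V$ be free. Then $F^\cn\otimes V\we(F\otimes V)^\cn$. Thus $W(V)$ is $(-2)$-truncated by Proposition~\ref{prop:devissage}, while $N_{F^\cn}(V)$ is connective by Lemma~\ref{lem:realization}. It follows that $N_{F^\cn}(V)$ is the connective cover of $N_F(V)$, and that $W(V)\we\Omega\tau_{\leq-1}N_F(V)$. Applying $L$ and using (iii), we find
$$LW(V)\we\Omega\tau_{\leq-1}LN_F(V)\we\Omega\tau_{\leq-1}P_F(V),$$
naturally in the free spectrum $V$. The right-hand side preserves direct sums. Hence, for a finite pointed set $I$, the assembly map $\Sigma^\infty I\otimes LW(\Sph)\to LW(\Sigma^\infty I)$ is an equivalence. Therefore
$$LW(\Sph^m)\we|LW(\Sigma^\infty S^m_\bullet)|\we\Sigma^mLW(\Sph).$$
So each $\Omega^mLW(\Sph^m)$ is $(-2)$-truncated, and so is their colimit.
\end{proof}

Write $\pi_0F$ for the discrete bimodule $(X,Y)\mapsto\Hom(X,FY)$.

\begin{corollary}\label{cor:discrete}
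If $F$ and $\Sigma^{-1}F$ are convergent, then $\THH(\Cscr^\cn;\pi_0F)$ is discrete.
\end{corollary}

\begin{proof}
There is a cofiber sequence $\Sigma(\Sigma^{-1}F)^\cn\to F^\cn\to\pi_0F$, and its first map is compatible with the maps to $F$. Apply the exact functor $P(\Cscr^\cn;-)$. By Theorem~\ref{thm:comparison}, the first map becomes $\tau_{\geq 1}P(\Cscr;F)\to\tau_{\geq 0}P(\Cscr;F)$. Its cofiber is discrete, and it is $\THH(\Cscr^\cn;\pi_0F)$ by Theorem~\ref{thm:trace}(a).
\end{proof}

\section{The Serre bimodule}\label{sec:serre}

We now assume the hypotheses of Theorem~\ref{mt:main} and put $\Cscr=\Perfscr(X,\Rscr)$. Let $Z\subseteq X$ be the closed fiber. For $x\in X$, let $\dim x$ be the dimension of the closure of $x$.

If $p=0$, take $r=n+2$ and $a=2$. If $p>0$, take $r=p$ and let $a$ be a primitive root modulo $p$. In both cases $(r-1)!\,q(a)$ is a unit of $\pi_0\Lambda$, so all $\Lambda$-linear categories are $(r,a)$-local. In both cases we also have
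\begin{equation}\label{eq:r}
(r-1)\delta\geq n.
\end{equation}

We use Thomason's theorem for spectral schemes~\cite[Appendix~A]{cmnn}: if $U\subseteq X$ is open and $T\subseteq U$ is closed, then the objects of $\Dscr_\qc(U)$ supported on $T$ are generated by perfect complexes supported on $T$. Tensoring the generators with $\Rscr$ gives the same statement for $\Rscr$-modules. In particular, each $A\in\Cscr$ has a dual left $\Rscr$-module $A^\vee$, and $\hom(A,B)=\Gamma(X,B\otimes_\Rscr A^\vee)$. By properness, the homotopy groups of $\hom(A,B)$ are finitely generated over $\pi_0\Lambda$ for $A,B\in\Cscr$.

Let $E_0$ be an injective hull of the residue field of $\pi_0\Lambda$. Let $E$ be the $\Lambda$-module representing the cohomology theory $H\mapsto\Hom_{\pi_0\Lambda}(\pi_0H,E_0)$. The {\bf Serre bimodule} $S$ of $\Cscr$ is defined by
$$\hom(A,SB)=\hom_\Lambda(\hom(B,A),E).$$
Matlis duality gives natural isomorphisms
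\begin{equation}\label{eq:matlis}
\Pi_j(A,B)\iso\Hom_{\pi_0\Lambda}\bigl(\Hom(B,\Sigma^jSA),E_0\bigr).
\end{equation}

\begin{lemma}\label{lem:omega}
There is an $\Rscr$-bimodule $\omega$ in $\Dscr_\qc(X)$, bounded and with coherent homotopy sheaves, such that $S\we-\otimes_\Rscr\Gamma_Z\omega$. For each $x\in X$, the stalk $\omega_x$ is $c_x$-connective, where $c_x=\max(\delta,\dim x-n)$.
\end{lemma}

\begin{proof}
Let $D$ be the $\m$-adic completion of $E$. Let $\omega_X$ be the image of $D$ under the right adjoint of $\Gamma(X,-)\colon\Dscr_\qc(X)\to\Mod(\Lambda)$. Write $\mathbb{D}G$ for the internal mapping object from $G$ to $\omega_X$, and put $\omega=\mathbb{D}\Rscr$. By adjunction and dualizability,
$$\hom(A,B\otimes_\Rscr\omega)\we\hom_\Lambda(\hom(B,A),D).$$
The right side is the completion of $\hom(A,SB)$. The homotopy groups of $\hom(A,SB)$ are Matlis duals of finitely generated modules, so they are $\m$-power torsion. Applying $\Gamma_\m$ therefore gives $\hom(A,B\otimes_\Rscr\Gamma_Z\omega)\we\hom(A,SB)$.

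The complex $\hom_\Lambda(\pi_0\Lambda,D)$ is the derived completion of $E_0$, which is the normalized dualizing complex of $\pi_0\Lambda$. So, for a coherent sheaf $G$ on the underlying scheme of $X$, the object $\mathbb{D}G$ is the classical Grothendieck dual of $G$, taken with respect to a dualizing complex that is normalized at closed points. In particular it is bounded and coherent, and $\pi_j\mathbb{D}G$ has support of dimension at most $j$~\cite[Tag~0A7U]{stacks}. Now $\omega$ is a finite extension of the objects $\Sigma^{-i}\mathbb{D}(\pi_i\Rscr)$ for $0\leq i\leq n$. Hence $\omega$ is bounded and coherent, and $\omega_x$ is $(\dim x-n)$-connective.

It remains to show that $\omega$ is $\delta$-connective, which can be checked at a closed point $x$. Let $K$ be the Koszul complex on generators of the ideal of $x$ in an affine neighborhood, extended by zero to $X$. Since $\Gamma_x\Rscr$ is $(-\delta)$-truncated, so is
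$$H=\Gamma(X,K^\vee\otimes\Rscr)\we K^\vee\otimes\Gamma_x\Rscr.$$
The point $x$ lies in $Z$ by properness, so $H$ is $\m$-torsion. Thus
$$\Gamma(X,K\otimes\omega)\we\hom_\Lambda(H,D)\we\hom_\Lambda(H,E)$$
is $\delta$-connective. By Nakayama's lemma, $\omega_x$ is $\delta$-connective.
\end{proof}

\begin{proposition}\label{prop:convergent}
The bimodule $\Sigma^jS$ is convergent for every $j\geq 0$.
\end{proposition}

\begin{proof}
Put $M=\Sigma^j\omega$ and $F=\Sigma^jS$. We check the three conditions of Definition~\ref{def:convergent}.

We have $\hom(A,F^kB)=\Gamma_Z(X,B\otimes_\Rscr M^{\otimes k}\otimes_\Rscr A^\vee)$. Since $M$ is $1$-connective and $X$ has finite dimension, this spectrum is $(k-b)$-connective for a constant $b$ depending on $A$ and $B$. This proves (i).

For a finite spectrum $V$, define a presheaf of spectra on $X$ by
$$\Nscr_V(U)=N\bigl(\Perfscr(U,\Rscr);M|_U\otimes V\bigr),$$
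and define $\Qscr_V$ in the same way using $Q$. Tensoring with $M$ is $\Oscr_X$-linear. It therefore preserves both the modules supported on a closed subset $T$ and their right orthogonal. By Lemma~\ref{lem:localization}, the fiber of $\Nscr_V(U)\to\Nscr_V(U\setminus T)$ is computed from the perfect modules supported on $T$. This category and its bimodule do not change if $U$ is replaced by a smaller neighborhood of $T$. Hence $\Nscr_V$ vanishes on the empty set and satisfies Mayer--Vietoris. These properties pass to fibers and colimits, so they hold for $\Qscr_V$, for $L\Qscr_V$, and for $|\Nscr_{\Sigma^\infty S^m_\bullet}|$.

The bimodule $\Gamma_ZM$ agrees with $M$ on modules supported on $Z$, and it vanishes over $X\setminus Z$. Applying Lemma~\ref{lem:localization} to both bimodules gives
\begin{equation}\label{eq:supports}
N_F(V)\we\Gamma_Z(X,\Nscr_V),\qquad LQ_F(V)\we\Gamma_Z(X,L\Qscr_V),
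\end{equation}
naturally in $V$. Here $\Gamma_Z(X,-)$ is the fiber of restriction to $X\setminus Z$.

If $U$ is affine, then $\Rscr(U)$ is a connective $\EE_1$-ring and $M(U)$ is a $1$-connective bimodule. By Lemma~\ref{lem:realization}, the map $|\Nscr_{\Sigma^\infty S^m_\bullet}|\to\Nscr_{\Sph^m}$ is an equivalence on affine opens. By Mayer--Vietoris it is an equivalence on all opens. With~\eqref{eq:supports}, this proves (ii).

For (iii), let $V$ be free and let $\Fscr_i$ be the $i$th homotopy sheaf of $L\Qscr_V$. As $M$ is bounded and coherent, it is $c_x$-connective on all sufficiently small affine neighborhoods of $x$. By Lemma~\ref{lem:estimate}, the stalk of $\Fscr_i$ at $x$ vanishes for $i<rc_x$. By~\eqref{eq:r},
$$rc_x=c_x+(r-1)c_x\geq(\dim x-n)+(r-1)\delta\geq\dim x.$$
Thus $\Fscr_i$ has zero stalk at every point of dimension greater than $i$. In particular $\Fscr_i=0$ for $i<0$. The support of any local section of $\Fscr_i$ has closure of dimension at most $i$, as one sees at its generic points. So $\Fscr_i$ is a filtered union of subsheaves supported on closed sets of dimension at most $i$. Grothendieck's vanishing theorem with supports~\cite[Tag~0A3G]{stacks} gives $\mathrm{H}^s_Z(X,\Fscr_i)=0$ for $s>i$. Since $X$ is noetherian of finite dimension, the Brown--Gersten spectral sequence~\cite{bg}
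$$\mathrm{H}^s_Z(X,\Fscr_i)\Longrightarrow\pi_{i-s}\Gamma_Z(X,L\Qscr_V)$$
converges. Its abutment therefore vanishes in negative degrees, which proves (iii).
\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{mt:main}]
Let $j\geq 1$. By Proposition~\ref{prop:convergent} and Corollary~\ref{cor:discrete}, the spectrum $\THH(\Cscr^\cn;\pi_0\Sigma^jS)$ is discrete. The bimodule $\pi_0\Sigma^jS$ takes values in $\pi_0\Lambda$-modules, and $E_0$ is injective. So~\eqref{eq:matlis} and the tensor-hom adjunction give
$$\THH^s(\Cscr^\cn;\Pi_j)\iso\Hom_{\pi_0\Lambda}\bigl(\pi_s\THH(\Cscr^\cn;\pi_0\Sigma^jS),E_0\bigr)=0\qquad\text{for }s\geq 1.$$
By Proposition~\ref{prop:obstruction}, a graded equivalence $\Phi\colon h\Cscr\to h\Dscr$ lifts to a functor $f$, and any two equivalences lifting $\Phi$ are equivalent.

Suppose that $f$ is not an equivalence, and let $A$ be the object given by Lemma~\ref{lem:detection}. Since $\Hom(A,A)$ is a noetherian module, we can pass to a summand and assume that $A$ is indecomposable. Then $\Hom(-,A)$ is simple and injective in $\fp(h\Cscr)$. So every non-zero map $A\to B$ in $\Cscr$ is a split monomorphism.

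By~\eqref{eq:matlis}, there is a non-zero map $w\colon A\to SA$ in $\Ind(\Cscr)$. It is a filtered colimit of non-zero maps $A\to B_i$ with $B_i\in\Cscr$, and these are split monomorphisms. Each $S^kw\colon S^kA\to S^{k+1}A$ is then also a filtered colimit of split monomorphisms, so it induces an injection on $\Hom(A,-)$. Hence $\Hom(A,S^kA)\neq 0$ for all $k$. This contradicts condition (i) for the convergent bimodule $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc:lift}]
The essential image of the functor is a triangulated subcategory of $h\Dscr$. It is therefore the homotopy category of a full stable subcategory of $\Dscr$, and Theorem~\ref{mt:main} applies.
\end{proof}

The passage from perfect complexes to the larger categories follows a familiar pattern; compare~\cite{lo,antieau,cns-metrics}.

\begin{proof}[Proof of Corollary~\ref{mc:unique}]
The case of $\Perf(X,\Rscr)$ is immediate. Any enhancement $\Dscr$ of $\D(X,\Rscr)$ is compactly generated~\cite[Section~1.4.4]{ha}, and $\Dscr^\omega$ is an enhancement of $\Perf(X,\Rscr)$. So $\Dscr\we\Ind(\Dscr^\omega)\we\Dscr(X,\Rscr)$.

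Now let $\Phi\colon\D^b_\coh(X,\Rscr)\to h\Dscr$ be a triangulated equivalence. By Corollary~\ref{mc:lift}, its restriction to perfect modules lifts to an exact functor $f\colon\Cscr\to\Dscr$. Let $\rho\colon\Dscr\to\Ind(\Cscr)=\Dscr(X,\Rscr)$ be the restricted Yoneda functor along $f$. Then $\Hom(A,\rho\Phi G)\iso\Hom(A,G)$, naturally in $A\in h\Cscr$.

Every connective object of $\Dscr_\qc(X)$ is a filtered colimit of connective perfect complexes~\cite[Section~9.6.1]{sag}. So a connective $\Rscr$-module with coherent $\pi_0$ receives a map from a connective perfect $\Rscr$-module which is surjective on $\pi_0$. Killing homotopy sheaves one at a time, we can write any $G\in\D^b_\coh(X,\Rscr)$ as the colimit of a sequence of perfect modules $A_m$ such that $\cofib(A_m\to G)$ is $m$-connective. The corresponding maps $A_m\to\rho\Phi G$ are compatible up to homotopy, so they induce a map $G\to\rho\Phi G$. This map is bijective on $\Hom(A,-)$ for all $A\in\Cscr$. Thus $\rho\Phi G\we G$, and $\rho$ has essential image $\Dscr^b_\coh(X,\Rscr)$.

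Finally, fix bounded coherent $G$ and $H$. Choose a triangle $A\to G\to G'$ with $A$ perfect and $G'$ so highly connective that $\Hom(G',H)=\Hom(\Sigma^{-1}G',H)=0$. The same vanishing holds after applying $\Phi$. It also holds after applying $\rho\Phi$, since $\rho\Phi G'\we G'$ and $\rho\Phi H\we H$. Hence the map $\Hom(\Phi G,\Phi H)\to\Hom(\rho\Phi G,\rho\Phi H)$ is identified with the corresponding map for $A$ in place of $G$. That map is bijective by the Yoneda lemma. So the exact functor $\rho$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc:stable}]
For power series, replace $\Lambda$ by the flat $\EE_\infty$-$\Lambda$-algebra $\Lambda[[x_1,\ldots,x_d]]$ and let $X$ be its spectrum. For projective space, let $X$ be the flat projective space $\PP^d_\Lambda$. In both cases put $\Rscr=R\otimes_\Lambda\Oscr_X$. The underlying scheme of $X$ is flat over the original ring $\pi_0\Lambda$, with regular closed fiber of dimension $d$. So each $\pi_i\Rscr$ has depth at least $d$ at closed points, and $\Rscr$ has depth at least $\delta=d-n$. If $d\geq\max(1,2n)$, then $\delta\geq\max(1,n)$. If $d\geq n+1$, then $\delta\geq 1$. Now apply Theorem~\ref{mt:main}.
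\end{proof}

\section{Counterexamples and questions}\label{sec:examples}

\subsection{Negative depth}

We use the following theorem of Patchkoria and Pstr\k{a}gowski~\cite[Theorem~1.1 and Example~1.2]{pp}. Let $A$ be an $\EE_1$-ring such that $\pi_*A$ is concentrated in degrees divisible by $l$ and has graded global dimension $g<l$. Then $\Mod(A)$ and $\Dscr(\pi_*A)$ have equivalent homotopy $(l-g)$-categories, where $\pi_*A$ is given the zero differential.

If $l-g\geq 2$, then the induced equivalence of homotopy categories is triangulated. Indeed, the homotopy $2$-category determines the suspension, since $\Sigma X$ corepresents $\pi_1\Map(X,-)$. It also determines triple Toda brackets. Finally, a triangle is distinguished exactly when it induces long exact sequences on all $\Hom(Y,-)$ and its Toda bracket contains the identity~\cite{heller}.

\begin{proof}[Proof of Theorem~\ref{mt:sharp}]
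Let $B$ be any $\EE_1$-ring whose only non-zero homotopy groups are $\pi_0B=\Lambda$ and $\pi_nB=\Lambda$, the latter being the diagonal bimodule. We first show that the triangulated categories $\Perf(B)$ and $\D(B)$ do not depend on $B$.

There is a fiber sequence of $B$-modules $B\to\Lambda\xrightarrow{v}\Lambda[n+1]$. The ring spectrum $A=\End_B(\Lambda)$ is coconnective with $\pi_0A=\Lambda$, and applying $\hom_B(-,\Lambda)$ gives a cofiber sequence $\Sigma^{-n-1}A\xrightarrow{v}A\to\Lambda$. The class $v$ commutes with $\pi_0A$ because $\pi_nB$ is the diagonal bimodule. Hence $\pi_*A=\Lambda[v]$ with $|v|=-n-1$, which has graded global dimension $d+1$. Since $(n+1)-(d+1)\geq 2$, we obtain a triangulated equivalence $\D(A)\we\D(\Lambda[v])$.

The thick subcategory of $\Mod(B)$ generated by $\Lambda$ is equivalent to $\Perfscr(A)$, and $B$ corresponds to a shift of $A/v$. The compact module $A/v$ generates the kernel of the Ore localization $\Mod(A)\to\Mod(A[v^{-1}])$~\cite[Section~7.2.3]{ha}. So $\Perf(B)$ consists of the compact $A$-modules with $v$-power torsion homotopy. Equivalently, it consists of the compact objects $G$ such that, for each compact $G'$, the group $\Hom(G',\Sigma^iG)$ vanishes for $|i|\gg 0$. The localizing subcategory which they generate is $\D(B)$. Both descriptions are preserved by triangulated equivalences. Thus $\Perf(B)\we\Perf(R)$ and $\D(B)\we\D(R)$.

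The group $\THH^{n+2}(\CC;\CC)=\Hom_\CC(\Omega^{n+2}_{\CC/\QQ},\CC)$ is non-zero. Let $B_0\to\CC$ be the square-zero extension by $\CC[n]$ classified by a non-zero element. It has no section as a map of $\EE_1$-rings. Take $B=B_0[[x_1,\ldots,x_d]]$.

Suppose that $\Perfscr(B)\we\Perfscr(R)$. Then $B$ is the endomorphism ring of a perfect $R$-module. So it has some $\Lambda$-algebra structure for which $\pi_0B$ is a finite $\Lambda$-module. Consider the composite
$$\sigma\colon\CC\to\Lambda\to B\to B_0\to\CC.$$
The induced map $\Lambda\to\CC$ is finite, so it factors through the residue field. Hence $\sigma$ is a finite extension of algebraically closed fields, that is, an automorphism. Precomposing with $\sigma^{-1}$ gives a section of $B_0\to\CC$, a contradiction. So $\Perfscr(B)\not\we\Perfscr(R)$. Passing to compact objects shows that $\Dscr(B)\not\we\Dscr(R)$ as well.
\end{proof}

\subsection{Questions}

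Depth zero includes the $(-1)$-shifted symplectic derived schemes of Donaldson--Thomas theory. There $\omega$ is only connective, so Theorem~\ref{thm:trace}(b) does not apply to it.

\begin{question}
Does $\Perf(X)$ have a unique enhancement when $X$ is a proper quasi-smooth derived scheme of virtual dimension zero in characteristic zero?
\end{question}

Properness and completeness enter through the duality~\eqref{eq:matlis}. The bound on $n$ enters through Lemma~\ref{lem:estimate}, where the layer of weight $p$ cannot be separated from the layer of weight one.

\begin{question}
Does Corollary~\ref{mc:unique} hold for derived schemes of finite type and positive depth which are not proper? Is the inequality $n\leq(p-1)\delta$ necessary?
\end{question}

The last question concerns Remark~\ref{mr:limits}. Hu, Xi, and Zhang~\cite{hxz} found non-standard derived equivalences of finite-dimensional algebras by giving the identity functor an unusual suspension isomorphism. By Theorem~\ref{mt:main}, this is the only way in which a triangulated autoequivalence of $\Perf(X,\Rscr)$ can fail to lift as a triangulated functor.

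\begin{question}
Under the hypotheses of Theorem~\ref{mt:main}, is the identity of $\Sigma$ the only suspension isomorphism which makes the identity functor of $\Perf(X,\Rscr)$ triangulated?
\end{question}

\end{document}
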